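\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{them}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{Id}

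\title[A unipotent Wiener-Wintner theorem]{Weak disjointness, prounipotent factors and a unipotent Wiener-Wintner theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Wiener-Wintner theorem, and the multiple term return times theorem, from nilsequence weights to all weights generated by quasi-unipotent translations of finite volume homogeneous spaces. One null set serves for all Lie groups, lattices, translations and base points. The characteristic factor for the Wiener-Wintner averages is shown to be an inverse limit of quotients of unipotent systems, and such inverse limits are shown to be closed under factors. We also prove that a measure-preserving system which is \textit{weakly disjoint} from itself, in the sense of Lesigne, Rittaud and de la Rue, is weakly disjoint from every system.
\end{abstract}

\maketitle
\tableofcontents

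\section{Introduction.}

Nilsystems are the source of the best understood weights in pointwise ergodic theory. They form a small part of the family of homogeneous systems of zero entropy. Let $G$ be a connected Lie group, $\Gamma$ a lattice in $G$, and let $g\in G$ act on $M=G/\Gamma$ by translation. The system $(M,g)$ is \textit{quasi-unipotent} if all eigenvalues of $\Ad g$ have modulus one, and \textit{unipotent} if they all equal one. A \textit{quasi-unipotent sequence} is a sequence
$$a(n)=F(g^ny),$$
where $(M,g)$ is quasi-unipotent, $y\in M$, and $F:M\to\mathbb{C}$ is bounded and continuous. Basic nilsequences are examples,\footnote{Every nilsystem embeds in one whose group is connected, see \cite{Lei05}.} and so are the sequences read along horocycle orbits. Ratner's equidistribution theorem implies that every quasi-unipotent sequence has a mean. We ask whether these sequences are, all at once, good weights for the pointwise ergodic theorem. That is, given a measure-preserving system (m.p.s.) $(X,\mu,T)$ and $f\in L^1(\mu)$, is there a single null set outside of which
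\begin{equation}\label{eq:WW}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N a(n)f(T^nx)
\end{equation}
exists for all of them?

For the weights $e^{2\pi in\theta}$ this is the theorem of Wiener and Wintner (\cite{WW41}). Lesigne obtained it for polynomial phases in \cite{Les90}, and Host and Kra for nilsequences in \cite{HK09}. Uniform versions are due to Bourgain (\cite{B90}) for linear phases and to Eisner and Zorin-Kranich (\cite{EZK13}) for nilsequences. In another direction, Bourgain's return times theorem (\cite{BFKO89}) allows as a weight a typical orbit of an arbitrary system, and Rudolph (\cite{Ru98}) allows products of such weights. In \cite{ZK14}, Zorin-Kranich combined the two directions by inserting nilsequences in Rudolph's theorem. See \cite{BJT26} for quantitative polynomial versions and \cite{BK26} for a recent account of good weights.

The nilsequence results rest on the Host-Kra seminorms and the structure theorem of \cite{HK05}. These tools do not detect unipotent weights. Indeed, the time-one horocycle map is mixing, so all its pronilfactors are trivial, and yet it correlates with its own orbits. Our first theorem answers the question above.

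\begin{them}\label{thm:WW}
The following statements hold.
\begin{itemize}
\item[(I).] Let $(X,\mu,T)$ be an m.p.s. and $f\in L^1(\mu)$. For $\mu$-a.e. $x$, the limit \eqref{eq:WW} exists for every quasi-unipotent sequence $a$.
\item[(II).] Let $k\geq1$. For every m.p.s. $(X_1,\mu_1,T_1)$ and $f_1\in L^\infty(\mu_1)$, for $\mu_1$-a.e. $x_1$, for every m.p.s. $(X_2,\mu_2,T_2)$ and $f_2\in L^\infty(\mu_2)$, for $\mu_2$-a.e. $x_2$, and so on up to $x_k$, the limit
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N a(n)f_1(T_1^nx_1)\cdots f_k(T_k^nx_k)$$
exists for every quasi-unipotent sequence $a$.
\end{itemize}
\end{them}

Neither ergodicity of the systems nor compactness of $G/\Gamma$ is assumed, and the null sets do not depend on $G$, $\Gamma$, $g$, $y$ or $F$. The theorem fails for translations of positive entropy (Remark \ref{rem:entropy}). Its proof does not use the earlier Wiener-Wintner or return times theorems. In fact we show that for any class of weights with certain closure properties, the existence of means already implies (I) and (II) (Theorem \ref{thm:general}).

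Our second theorem identifies the object which takes the place of the pronilfactors. A \textit{unipotent quotient} is a measurable factor of $(M,\rho,u)$, where $(M,u)$ is a unipotent system and $\rho$ is an ergodic invariant probability measure.\footnote{By a theorem of Witte (\cite{W94}) such factors have an algebraic description as double coset spaces. We will not need this description.} A \textit{prounipotent system} is an inverse limit of a sequence of unipotent quotients. For instance, ergodic pronilsystems are prounipotent.

\begin{them}\label{thm:structure}
Every factor of a prounipotent system is prounipotent. Every ergodic m.p.s. $(X,\mu,T)$ has a largest prounipotent factor $\cU(X)$, and for $f\in L^1(\mu)$ the following are equivalent:
\begin{itemize}
\item[(I).] $\E(f|\cU(X))=0$.
\item[(II).] For $\mu$-a.e. $x$, the limit \eqref{eq:WW} is zero for every quasi-unipotent sequence $a$.
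\item[(III).] For $\mu$-a.e. $x$, for every $M=G/\Gamma$ as above, every compact set $C\subset G$ of quasi-unipotent elements and every $F\in C_0(M)$,
$$\lim_{N\to\infty}\ \sup_{g\in C,\ y\in M}\Big|\frac1N\sum_{n=1}^N F(g^ny)f(T^nx)\Big|=0.$$
\end{itemize}
\end{them}

For pronilsystems, closure under factors follows from \cite{HK05}, and a direct proof was recently given by Van Den Eeckhaut and Jamneshan (\cite{VJ26}). The main step towards Theorem \ref{thm:structure} concerns an ergodic joining of an \textit{arbitrary} system $X$ with a unipotent system. We show that it involves $X$ only through a factor which is a unipotent quotient (Theorem \ref{thm:joining}). Statements of this kind were known for horocycle flows and for simple systems, see \cite{Ra83,dJR87}.

In \cite{LRR03}, Lesigne, Rittaud and de la Rue introduced a notion designed for the study of double averages of non-commuting transformations (see also \cite{dlR06}). Two systems $(X,\mu,T)$ and $(Z,\nu,S)$ are \textit{weakly disjoint} if for all $f\in L^2(\mu)$ and $h\in L^2(\nu)$ there are sets of full measure $X_0\subset X$ and $Z_0\subset Z$ such that
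$$\frac1N\sum_{n=1}^N f(T^nx)h(S^nz)\quad\text{converges for all }(x,z)\in X_0\times Z_0.$$
They gave a criterion for an ergodic system to be weakly disjoint from every system: it should be weakly disjoint from all its ergodic self-joinings of all finite orders. This left open whether one test, against the system itself, suffices. The higher orders are not in general controlled by the lower ones. For example, Lesigne, Quas and Wierdl (\cite{LQW03}) found non-generic points in the fourth Cartesian power of the Morse system, although there are none in lower powers. Our third theorem shows that one test is nevertheless enough.

\begin{them}\label{thm:WD}
For an m.p.s. $(Z,\nu,S)$ the following are equivalent:
\begin{itemize}
\item[(I).] $(Z,\nu,S)$ is weakly disjoint from itself.
\item[(II).] $(Z,\nu,S)$ is weakly disjoint from every m.p.s.
\end{itemize}
\end{them}

For one fixed ergodic unipotent system and a full measure set of base points, the existence of \eqref{eq:WW} can already be deduced from the criterion of \cite{LRR03} and Ratner's theorem. Theorem \ref{thm:WW} requires treating all base points of uncountably many systems together.\\

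\noindent\textbf{Structure of the paper.} Section \ref{sec:prelim} collects background and reduces quasi-unipotent systems to unipotent ones. Theorem \ref{thm:structure} is proved in Section \ref{sec:structure}. Section \ref{sec:WD} contains a transfer principle for generic points and the proof of Theorem \ref{thm:WD}. In Section \ref{sec:WW} the transfer principle is iterated to give Theorem \ref{thm:WW}. The last two sections are independent of Section \ref{sec:structure}.

\section{Preliminaries.}\label{sec:prelim}

\subsection{Dynamical systems and generic points.}
An \textbf{m.p.s.} $(X,\mu,T)$ is an invertible measure-preserving transformation of a standard Borel probability space. Factors are identified with invariant sub-$\sigma$-algebras, and these are always taken modulo null sets. A set is \textbf{conull} if it contains a Borel set of full measure. A \textbf{topological dynamical system (t.d.s.)} $(X,T)$ is a homeomorphism of a compact metrizable space. We write $P(X)$ for the Borel probability measures on $X$ and $P_T(X)$ for the invariant ones. Every m.p.s. is isomorphic to a t.d.s. with an invariant measure. Our theorems are invariant under isomorphism, so we may always pass to such a model. We abbreviate
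$$\Av_N c(n)=\frac1N\sum_{n=1}^N c(n).$$

\begin{defn}
Let $T$ be a homeomorphism of a locally compact Polish space $X$. A point $x$ is \textbf{generic for} $\rho\in P(X)$ if $\Av_N\varphi(T^nx)\to\int\varphi\,d\rho$ for all bounded continuous $\varphi$. It is \textbf{generic} if it is generic for some $\rho\in P(X)$, not necessarily ergodic.
\end{defn}

In a t.d.s. the generic points form a Borel set, on which the associated measure $\rho_x$ is a Borel function of $x$. If $\mu\in P_T(X)$, then $\mu$-a.e. $x$ is generic with $\rho_x$ ergodic, and $\mu=\int\rho_x\,d\mu(x)$.

\begin{lem}\label{lem:limit}
Let $(X,T)$ be a t.d.s., let $\mu\in P_T(X)$ be ergodic and let $h\in L^1(\mu)$. Then $\mu$-a.e. $x$ has the following property. Suppose $(Z,S)$ is a t.d.s., $z_i\in Z$, $N_i\to\infty$ and $\Av_{N_i}\delta_{(T^nx,S^nz_i)}\to\lambda$. Then $\lambda$ is $T\times S$-invariant, its first marginal is $\mu$, and
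$$\Av_{N_i}h(T^nx)\psi(S^nz_i)\to\int h\otimes\psi\,d\lambda\qquad\text{for all }\psi\in C(Z).$$
\end{lem}

\begin{proof}
Take $h_j\in C(X)$ with $\|h-h_j\|_1\to0$. Almost every $x$ is generic for $\mu$ and satisfies $\Av_N|h-h_j|(T^nx)\to\|h-h_j\|_1$ for all $j$. For such $x$ the first two claims are clear, and the third holds for $h_j$. Replacing $h_j$ by $h$ changes each side, in the limit, by at most $\|h-h_j\|_1\|\psi\|_\infty$.
\end{proof}

\subsection{Analytic sets.}\label{subsec:analytic}
A subset of a Polish space is \textbf{analytic} if it is a continuous image of a Polish space, and \textbf{coanalytic} if its complement is analytic. Let $Y,Z$ be Polish and let $C\subset Y\times Z$ be coanalytic. We use the following facts (\cite[Section 14, Theorems 21.10 and 29.26]{K95}).
\begin{enumerate}
\item If $A\subset Z$ is analytic, then $\{y:(y,z)\in C\text{ for all }z\in A\}$ is coanalytic.
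\item The set $\{(y,\nu)\in Y\times P(Z):(y,z)\in C\text{ for $\nu$-a.e. }z\}$ is coanalytic.
\item Coanalytic sets are universally measurable. Hence, if $m=\int m_t\,d\tau(t)$ for a Borel family of probability measures, a coanalytic set is $m$-conull iff it is $m_t$-conull for $\tau$-a.e. $t$.
\end{enumerate}

\subsection{Isometric extensions.}
We write $Z\times_XW$ for the relatively independent joining of two extensions of $X$. The following theorem is due to Furstenberg and Zimmer (\cite{F77,Z76}, see also \cite[Chapters 3 and 9]{G03}).

\begin{thm}\label{thm:FZ}
Let $W\to X$ be an extension of ergodic systems. There is an intermediate factor $W\to V\to X$ with the following properties.
\begin{enumerate}
\item $V=X\times K/H$, with the product of $\mu$ and Haar measure and with the transformation $(x,kH)\mapsto(Tx,c(x)kH)$. Here $K$ is a compact metrizable group, $H$ is a closed subgroup, and $c:X\to K$ is a Borel map for which the group extension $(x,k)\mapsto(Tx,c(x)k)$ is ergodic.
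\item For every ergodic extension $Z\to X$, every invariant function on $Z\times_XW$ is measurable with respect to $Z\times_XV$.
\end{enumerate}
\end{thm}

\subsection{Quasi-unipotent systems.}
Finite products of (quasi-)unipotent systems are (quasi-)unipotent. We need two theorems of Ratner (\cite{Ra91a,Ra91b}, see also \cite{Ra95}).

\begin{thm}[Ratner]\label{thm:Ratner}
Let $(G/\Gamma,u)$ be a unipotent system.
\begin{enumerate}
\item Every ergodic $u$-invariant probability measure $\rho$ is concentrated on a single orbit of its stabilizer $\{h\in G:h_*\rho=\rho\}$.
\item Every point of $G/\Gamma$ is generic.
\end{enumerate}
\end{thm}

The passage from quasi-unipotent to unipotent translations by splitting off a torus is a familiar device (see \cite{S00}). We give a proof of the form we need.

\begin{lem}\label{lem:cover}
Let $(M,g)$ be a quasi-unipotent system. There are a unipotent system $(\tilde M,u)$, a closed invariant set $M^*\subset\tilde M$ and a proper continuous surjection $\pi:M^*\to M$ with $\pi\circ u=g\circ\pi$.
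\end{lem}

\begin{proof}
Write $M=G/\Gamma$. Passing to the universal cover, we may assume that $G$ is simply connected, so that $\Aut(G)=\Aut(\mathfrak g)$. This group is algebraic, hence contains the commuting semisimple and unipotent parts $s,v$ of $\Ad g$, and the one-parameter group $v^t=\exp(t\log v)$. The closure of $\{s^n:n\in\Z\}$ is a compact abelian Lie group. Let $K$ be its identity component, a torus. Choose $m\geq1$ with $s^m\in K$ and $s_0\in K$ with $s_0^m=s^m$. Let $A=K\times\R$ act on $G$ through $(\kappa,t)\mapsto\kappa v^t$.

We claim that $A$ fixes $g$. Each $\alpha\in A$ commutes with conjugation by $g$, so $\chi(\alpha)=g^{-1}\alpha(g)$ is central. As $A$ is connected, $\chi$ takes values in the identity component $V$ of the center. Since $G$ is simply connected, $V$ is a vector group. On the Lie algebra of $V$ the map $\Ad g$ is the identity, hence so are $s$ and $v$. Thus $A$ acts trivially on $V$, and $\chi:A\to V$ is a continuous homomorphism. It is trivial on the compact group $K$. It is also trivial at $(s^m,m)$, which acts as conjugation by $g^m$. Therefore it is trivial, as claimed.

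In $G'=G\rtimes A$ put $\alpha=(s_0,1)\in A$ and $z=g\alpha^{-1}$. By the claim $z$ commutes with $A$. As $\alpha^m$ acts on $G$ as conjugation by $g^m$, the element $z^m=g^m\alpha^{-m}$ is central in $G'$. The group $\Gamma'=\Gamma\langle z^m\rangle$ meets $G$ in $\Gamma$ and projects onto the lattice $\langle\alpha^m\rangle$ of $A$. So $\Gamma'$ is a lattice in $G'$, and $M$ is a closed $g$-invariant subset of $M'=G'/\Gamma'$, namely a fiber of $M'\to A/\langle\alpha^m\rangle$.

Let $\tau=(e,1)\in A$. Then $\Ad\tau$ is unipotent on the Lie algebra of $G'$, and $g=zs_0\tau$ with commuting factors. Let $u=(1/m,s_0,\tau)$ act on $\tilde M=\R/\Z\times K\times M'$. This is a unipotent system. Since $z^m$ acts trivially on $M'$, the formula
$$\pi(j/m,\kappa,y)=z^j\kappa y$$
defines a proper continuous surjection from the closed invariant set $(\frac1m\Z/\Z)\times K\times M'$ onto $M'$. It satisfies $\pi\circ u=g\circ\pi$. Take $M^*=\pi^{-1}(M)$.
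\end{proof}

\begin{cor}\label{cor:cover}
Let $(M,g)$ be a quasi-unipotent system.
\begin{enumerate}
\item Every point of $M$ is generic.
\item If $(X,T)$ is a t.d.s., every invariant $\lambda\in P(X\times M)$ is the image under $\id\times\pi$ of an invariant probability measure on $X\times M^*$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Lemma \ref{lem:cover} and Theorem \ref{thm:Ratner}(2). For (2), lift $\lambda$ by a Borel section of $\pi$ and take Ces\`aro averages of the lift under $T\times u$. All these averages project to $\lambda$, so they are tight because $\pi$ is proper. Any limit point is as required.
\end{proof}

\section{The maximal prounipotent factor.}\label{sec:structure}

This section is devoted to Theorem \ref{thm:structure}.

\subsection{A descending chain condition.}
Ratner's measure classification enters only through the next lemma.

\begin{lem}\label{lem:DCC}
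Let $(M_i,u_i)$, $i\geq0$, be unipotent systems and let $\rho$ be an ergodic invariant probability measure on $\prod_{i\geq0}M_i$, with coordinates $y_i$. Then the conditional law of $y_0$ given $(y_i)_{i\geq1}$ is measurable with respect to $(y_1,\dots,y_n)$ for some $n$.
\end{lem}

\begin{proof}
Write $M_i=G_i/\Gamma_i$. Let $\rho_n$ be the law of $(y_0,\dots,y_n)$, let $L_n\subset G_0\times\dots\times G_n$ be its stabilizer, and let $\kappa_n$ be the conditional law of $y_0$ given $y'=(y_1,\dots,y_n)$. The closed subgroups
$$N_n=\{h\in G_0:(h,e,\dots,e)\in L_n\}$$
decrease with $n$. So for $n\geq n_0$ they have the same identity component $N$. As $(u_0,\dots,u_n)\in L_n$, the element $u_0$ normalizes $N$. Fix $n\geq n_0$. Each $h\in N$ preserves $\kappa_n$ a.s. Using a countable dense subset of $N$, we see that $\kappa_n$ is a.s. $N$-invariant.

By Theorem \ref{thm:Ratner}(1), $\rho_n$ is concentrated on an $L_n$-orbit $O$. For $(y_0,y')\in O$, the fiber of $O$ over $y'$ is
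$$\{l_0y_0:(l_0,l')\in L_n,\ l'y'=y'\}.$$
There are only countably many $l'$ with $l'y'=y'$. For each of them the admissible $l_0$, if any, form a coset of $N_n$. As $N_n/N$ is countable, $\kappa_n$ is a.s. concentrated on countably many $N$-orbits. Hence the measurable function
$$(y_0,y')\mapsto\kappa_n(y')(Ny_0)$$
is positive $\rho_n$-a.e. It is invariant because $u_0$ normalizes $N$, so it is constant by ergodicity. Thus there is an integer $m_n$ such that a.s. $\kappa_n$ gives mass $1/m_n$ to each of exactly $m_n$ orbits of $N$. An orbit carries at most one $N$-invariant probability measure, so $\kappa_n$ is determined by this set of orbits.

Since $\kappa_n=\E(\kappa_{n+1}|y_1,\dots,y_n)$, the orbits charged by $\kappa_{n+1}$ are a.s. among those charged by $\kappa_n$. Therefore $m_{n+1}\leq m_n$, and equality forces $\kappa_{n+1}=\kappa_n$ a.s. The sequence $\kappa_n$ is thus eventually constant, and the martingale convergence theorem completes the proof.
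\end{proof}

\begin{lem}\label{lem:finite}
The following statements hold.
\begin{enumerate}
\item If two factors of an ergodic m.p.s. are unipotent quotients, then so is their join.
\item Let $(M_i,u_i)$, $i\geq1$, be unipotent systems and let $Z=\prod_{i\geq1}M_i$ carry an ergodic invariant probability measure. A factor of $Z$ which is a unipotent quotient is measurable with respect to finitely many coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $p_i:X\to V_i$ and $q_i:(M_i,\rho_i,u_i)\to V_i$, $i=1,2$, be the factor maps. Relatively independent joinings over $V_1$ and $V_2$ give an invariant measure on $X\times M_1\times M_2$ for which $p_i(x)=q_i(y_i)$ a.s. Almost every ergodic component satisfies these identities and has the same marginal on $X$. Its marginal on $M_1\times M_2$ is ergodic and has the join of $V_1$ and $V_2$ as a factor.

(2) Let $p:Z\to V$ and $q:(M_0,\rho_0,u_0)\to V$ be the factor maps. As in (1), there is an ergodic joining of $M_0$ and $Z$ for which $q(y_0)=p(z)$ a.s. By Lemma \ref{lem:DCC} the conditional law of $y_0$ given $z$ depends on finitely many coordinates of $z$. Its image under $q$ is $\delta_{p(z)}$.
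\end{proof}

\subsection{Joinings with an arbitrary system.}
By a \textbf{joining} of an m.p.s. $(X,\mu,T)$ with a quasi-unipotent system $(M,g)$ we mean a $T\times g$-invariant $\lambda\in P(X\times M)$ with first marginal $\mu$. Write $\lambda=\int\delta_x\times\lambda_x\,d\mu(x)$. Then $\lambda_{Tx}=g_*\lambda_x$ a.e., so the map $x\mapsto\lambda_x$ generates a factor $\cB_\lambda$ of $X$.

The law of large numbers shows that $\cB_\lambda$ is a factor of a countable self-joining of $M$. This argument comes from \cite{GTW00,LPT00} and is used in Step 1 below. The point of the next theorem is that finitely many coordinates suffice.

\begin{thm}\label{thm:joining}
Let $\lambda$ be an ergodic joining of an m.p.s. $(X,\mu,T)$ with a unipotent system $(M,u)$. Then $\cB_\lambda$ is a unipotent quotient.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:FZ} to $W=(X\times M,\lambda)\to X$. We obtain $V=X\times K/H$ and the ergodic group extension $\hat X=X\times K$. The group $K$ acts on $\hat X$ by the automorphisms $R_s(x,k)=(x,ks)$. Let $\kappa:V\to P(M)$ be the conditional law, in $W$, of the $M$-coordinate given $V$. For $t\in K$ define an equivariant map
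$$\kappa_t:\hat X\to P(M),\qquad\kappa_t(x,k)=\kappa(x,ktH),$$
and let $\cV_t$ be the factor of $\hat X$ which it generates. We have
\begin{equation}\label{eq:translate}
\kappa_{st}=\kappa_t\circ R_s.
\end{equation}
So all the $\cV_t$ are isomorphic, and $t\mapsto\kappa_t$ is continuous for convergence in measure. Since $\lambda_x=\int_K\kappa_t(x,k)\,dt$ a.e., the factor $\cB_\lambda$ is contained in $\cY=\bigvee_{t\in K}\cV_t$. It suffices to show that $\cY$ is a unipotent quotient.

\textit{Step 1: an extension in which all $\kappa_t$ can be read from countably many points of $M$.} Let $(t_j)$ be dense in $K$. Given $\hat x\in\hat X$, choose points $y_{j,i}\in M$, $i,j\in\N$, independently, with $y_{j,i}$ of law $\kappa_{t_j}(\hat x)$. This defines an invariant measure on $\hat X\times M^{\N\times\N}$ for which a.s.
$$\kappa_{t_j}(\hat x)=\lim_{I\to\infty}\frac1I\sum_{i=1}^I\delta_{y_{j,i}}\qquad\text{for all }j.$$
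Let $Z$ be an ergodic component for which these identities hold a.s. and whose marginal on $\hat X$ is the given one. Relabel the $M$-coordinates as $y_1,y_2,\dots$. Let $\cZ_n$ be the factor of $Z$ generated by $y_1,\dots,y_n$, which is a unipotent quotient, and let $\cZ_\infty=\bigvee_n\cZ_n$. Each $\kappa_{t_j}$ is $\cZ_\infty$-measurable. By continuity, so is $\kappa_t$ for every $t\in K$.

\textit{Step 2: each $\cV_t$ is a unipotent quotient.} Consider $(z,w)\in Z\times_XW$, where $z$ lies over $(x,k)\in\hat X$ and $w$ lies over $(x,k'H)\in V$. The function $\theta=k^{-1}k'H$ is invariant, Haar distributed on $K/H$ and independent of $z$. It identifies $Z\times_XV$ with the product of the ergodic system $Z$ and the identity on $K/H$. By Theorem \ref{thm:FZ}(2), $\theta$ generates the invariant $\sigma$-algebra of $Z\times_XW$. The conditional measures given $\theta$ are therefore a.e. ergodic.

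Given $z$ and $\theta=tH$, the $M$-coordinate $y_0$ of $w$ has law $\kappa_t(x,k)$. Thus for a.e. $t$, the joining of $Z$ with $M$ whose conditional measures are $\kappa_t$ is ergodic. In this joining the conditional law of $y_0$ given $\cZ_\infty$ is $\kappa_t$, by Step 1. Lemma \ref{lem:DCC} gives $\cV_t\subset\cZ_n$ for some $n$. Hence one of the $\cV_t$ is a unipotent quotient, and by \eqref{eq:translate} all of them are.

\textit{Step 3: uniformity in $t$.} The sets $E_n=\{t\in K:\cV_t\subset\cZ_n\}$ are closed. By Steps 1 and 2 and Lemma \ref{lem:finite}(2) they cover $K$. By Baire's theorem some $E_n$ has non-empty interior, so $K=s_1E_n\cup\dots\cup s_rE_n$ for suitable $s_i\in K$. The factor $\cY_0=\bigvee_{t\in E_n}\cV_t$ of $\hat X$ lies in $\cZ_n$, hence is a unipotent quotient. By \eqref{eq:translate},
$$\cY=\bigvee_{i=1}^rR_{s_i}^{-1}\cY_0.$$
This is a unipotent quotient by Lemma \ref{lem:finite}(1).
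\end{proof}

\subsection{The characteristic factor.}

\begin{defn}
For an ergodic m.p.s. $X$, let $\cU(X)$ be the join of all factors of $X$ which are unipotent quotients.
\end{defn}

By Lemma \ref{lem:finite}(1) and separability, $\cU(X)$ is generated by an increasing sequence of unipotent quotients. It is therefore the largest prounipotent factor of $X$.

\begin{prop}\label{prop:orth}
Let $(X,\mu,T)$ be ergodic and $f\in L^1(\mu)$. Then $\E(f|\cU(X))=0$ iff
\begin{equation}\label{eq:orth}
\int f\otimes F\,d\lambda=0
\end{equation}
for every joining $\lambda$ of $X$ with a quasi-unipotent system $(M,g)$ and every bounded continuous $F$ on $M$.
\end{prop}

\begin{proof}
Suppose $\E(f|\cU(X))=0$. We prove \eqref{eq:orth} for all bounded Borel $F$. By Corollary \ref{cor:cover}(2) we may assume that $(M,g)$ is unipotent. Almost every ergodic component of $\lambda$ has first marginal $\mu$, so we may also assume that $\lambda$ is ergodic. By Theorem \ref{thm:joining} the bounded function $x\mapsto\int F\,d\lambda_x$ is $\cU(X)$-measurable, and \eqref{eq:orth} follows.

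Conversely, suppose \eqref{eq:orth} always holds. Let $V$ be a factor of $X$ which is a unipotent quotient, with factor map $q:(M,\rho,u)\to V$. For the relatively independent joining over $V$, \eqref{eq:orth} reads $\int(\E(f|V)\circ q)\,F\,d\rho=0$. As $F$ is arbitrary, $\E(f|V)=0$. Martingale convergence gives $\E(f|\cU(X))=0$.
\end{proof}

For a locally compact space $M$ we write $M^+=M\cup\{\infty\}$ for its one-point compactification, in which $\infty$ is isolated if $M$ is compact. If $M=G/\Gamma$, then $G$ acts continuously on $M^+$ and fixes $\infty$.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $p:Z\to X$ be a factor map with $Z$ prounipotent, and let $f\in L^2(X)$ satisfy $\E(f|\cU(X))=0$. A joining of $Z$ with a quasi-unipotent system projects to a joining of $X$ with it. By Proposition \ref{prop:orth}, applied first to $X$ and then to $Z$, we get $\E(f\circ p\,|\,\cU(Z))=0$. As $\cU(Z)$ is the whole $\sigma$-algebra of $Z$, it follows that $f=0$. Thus $X$ is prounipotent. It remains to prove the equivalences.

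(I) $\Rightarrow$ (III). Assume that $(X,T)$ is a t.d.s. and let $x$ be as in Lemma \ref{lem:limit} for $h=f$. Suppose the conclusion fails at $x$ for some $M$, $C$ and $F$. Then there are $N_i\to\infty$, $g_i\in C$ and $y_i\in M$ such that $\Av_{N_i}F(g_i^ny_i)f(T^nx)$ stays away from zero. Consider the t.d.s. $C\times M^+$ with $S(g,y)=(g,gy)$, and set $F(\infty)=0$. Along a subsequence, $g_i\to g\in C$ and the empirical measures of $(x,g_i,y_i)$ converge. By Lemma \ref{lem:limit}, the limit is a $T\times g$-invariant measure $\lambda$ on $X\times\{g\}\times M^+$ with first marginal $\mu$ and $\int f\otimes F\,d\lambda\neq0$. Some ergodic component of $\lambda$ has the same two properties. This component gives positive, hence full, measure to the invariant set $X\times\{g\}\times M$. This contradicts Proposition \ref{prop:orth}.

(III) $\Rightarrow$ (II). Let $x$ satisfy (III) and $\Av_N(|f|1_{|f|>L})(T^nx)\to\int_{|f|>L}|f|\,d\mu$ for all integers $L\geq0$. Let $a(n)=F(g^ny)$ with $|F|\leq1$. By Corollary \ref{cor:cover}(1), $y$ is generic for some $\rho\in P(M)$. For a compactly supported continuous $\chi:M\to[0,1]$, applying (III) to $F\chi$ gives
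$$\limsup_N|\Av_Na(n)f(T^nx)|\leq L\int(1-\chi)\,d\rho+\int_{|f|>L}|f|\,d\mu.$$
The right side can be made arbitrarily small by choosing first $L$ and then $\chi$.

(II) $\Rightarrow$ (I). For $\lambda$ and $F$ as in Proposition \ref{prop:orth}, the ergodic averages of $f\otimes F$ tend to zero $\lambda$-a.e. By the ergodic theorem \eqref{eq:orth} holds.
\end{proof}

\section{Weak disjointness.}\label{sec:WD}

We now turn to Theorem \ref{thm:WD}. Testing a sequence against typical points of the system it generates goes back to \cite{BFKO89}, and the use of limit joinings in this context to \cite{LRR03}. We decompose a function with respect to the closed \textit{linear span} of the images of Markov operators, rather than the factor they generate.\footnote{Images of Markov operators are used to study orthogonality of sequences in \cite{GLR24}.} This is why only pairs of points appear in the hypothesis.

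\begin{prop}[Transfer principle]\label{prop:transfer}
Let $(Z,S)$ be a t.d.s. and let $A,B\subset Z$, with $A$ analytic. Assume:
\begin{itemize}
\item[(a)] every $a\in A$ is generic for a measure for which $B$ is conull;
\item[(b)] every point of $A\times B$ is generic for $S\times S$.
\end{itemize}
Let $(X,T)$ be a t.d.s. and $\mu\in P_T(X)$. Then for $\mu$-a.e. $x$, the point $(x,a)$ is generic for every $a\in A$.
\end{prop}

\begin{proof}
The set of $x$ satisfying the conclusion does not depend on $\mu$, and it is coanalytic by Subsection \ref{subsec:analytic}. By the ergodic decomposition we may therefore assume that $\mu$ is ergodic.

Let $J$ be the set of $\lambda\in P_{T\times S}(X\times Z)$ which have first marginal $\mu$ and for whose second marginal $B$ is conull. For $\lambda=\int\delta_x\times\lambda_x\,d\mu(x)\in J$ and $\varphi\in C(Z)$ put
$$\Phi_{\lambda,\varphi}(x)=\int\varphi\,d\lambda_x.$$
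Let $\mathcal H\subset L^2(\mu)$ be the closed linear span of these functions. It is stable under complex conjugation. Let $\Pi$ be the orthogonal projection onto $\mathcal H$.

Fix $\lambda\in J$ and $\varphi\in C(Z)$. For $\mu$-a.e. $x$, the set $B$ is $\lambda_x$-conull and $\lambda_{T^nx}=S^n_*\lambda_x$ for all $n$. For such $x$, for \textit{every} $a\in A$ and every $\psi\in C(Z)$,
\begin{equation}\label{eq:mixture}
\Av_N\Phi_{\lambda,\varphi}(T^nx)\psi(S^na)=\int\Av_N\varphi(S^nb)\psi(S^na)\,d\lambda_x(b).
\end{equation}
By (b) and dominated convergence, \eqref{eq:mixture} converges as $N\to\infty$.

Now let $f\in C(X)$ and $\varepsilon>0$. Choose a finite linear combination $s$ of functions $\Phi_{\lambda,\varphi}$ with $\|\Pi f-s\|_2\leq\varepsilon$, and put $r=f-s$. For every $\lambda\in J$ and $\psi\in C(Z)$,
\begin{equation}\label{eq:small}
\Big|\int r\otimes\psi\,d\lambda\Big|=\Big|\int r\,\Phi_{\lambda,\psi}\,d\mu\Big|=\Big|\int(\Pi f-s)\Phi_{\lambda,\psi}\,d\mu\Big|\leq\varepsilon\|\psi\|_\infty.
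\end{equation}
Let $x$ be as in Lemma \ref{lem:limit} for $h=r$, and let $a\in A$. By (a), every limit of the empirical measures of $(x,a)$ belongs to $J$. So \eqref{eq:small} gives
$$\limsup_N|\Av_Nr(T^nx)\psi(S^na)|\leq\varepsilon\|\psi\|_\infty.$$
Combine this with the convergence of \eqref{eq:mixture} for the finitely many terms of $s$. Outside a null set depending only on $f$ and $\varepsilon$, for all $a\in A$ and $\psi\in C(Z)$, the limit points of $\Av_Nf(T^nx)\psi(S^na)$ form a set of diameter at most $2\varepsilon\|\psi\|_\infty$. Let $\varepsilon\to0$ along a sequence and let $f$ run over a countable dense subset of $C(X)$. The functions $f\otimes\psi$ span a dense subspace of $C(X\times Z)$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WD}]
Only (I) $\Rightarrow$ (II) needs proof. Let $(X,\mu,T)$ be an m.p.s. We may assume that $(Z,S)$ and $(X,T)$ are t.d.s. Applying (I) to all pairs from a countable dense subset of $C(Z)$, we find a $\nu$-conull Borel set $B$ such that every point of $B\times B$ is generic. Let $A$ be the set of points of $B$ which are generic for a measure giving full mass to $B$. This set is Borel, and it is $\nu$-conull by the ergodic decomposition. Proposition \ref{prop:transfer} gives a $\mu$-conull set $X'$ such that every point of $X'\times A$ is generic.

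Let $f\in L^2(\mu)$ and choose $f_j\in C(X)$ with $\sum_j\|f-f_j\|_2^2<\infty$. By the ergodic theorem there is a conull $X_0\subset X'$ on which
$$\sup_N\Av_N|f|^2(T^nx)<\infty\quad\text{and}\quad\lim_j\lim_N\Av_N|f-f_j|^2(T^nx)=0.$$
For $h\in L^2(\nu)$ choose $h_j\in C(Z)$ and $Z_0\subset A$ in the same way. Let $(x,z)\in X_0\times Z_0$. The averages $\Av_Nf_j(T^nx)h_j(S^nz)$ converge for every $j$. By the Cauchy-Schwarz inequality, $\Av_Nf(T^nx)h(S^nz)$ is a Cauchy sequence.
\end{proof}

\section{A unipotent Wiener-Wintner theorem.}\label{sec:WW}

Finally we prove Theorem \ref{thm:WW}. Let $\mathbb D\subset\mathbb C$ be the closed unit disc and $\Omega=\mathbb D^\Z$. We denote by $\sigma$ the shift on $\Omega$ and on its powers $\Omega^j$, $j\geq0$. The space $\Omega^0$ consists of one point, the empty tuple.

\begin{defn}
A set $\cA\subset\Omega$ is \textbf{admissible} if it is analytic, contains the constant sequence $1$, is closed under pointwise products and complex conjugation, and contains the $\sigma$-orbit closure of each of its elements.
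\end{defn}

\begin{thm}\label{thm:general}
Let $\cA$ be admissible and assume that $\lim_N\Av_Na(n)$ exists for every $a\in\cA$. Then both parts of Theorem \ref{thm:WW} hold with $\cA$ in place of the set of quasi-unipotent sequences.
\end{thm}

\subsection{Good tuples.}
Fix $\cA$ as in Theorem \ref{thm:general}.

\begin{defn}
A tuple $w\in\Omega^j$ is \textbf{$0$-good} if $(a,w)\in\Omega^{1+j}$ is generic for every $a\in\cA$. It is \textbf{$(k+1)$-good} if for every $l\geq1$ and every $\nu\in P_\sigma(\Omega^l)$, the tuple $(w,\omega)$ is $k$-good for $\nu$-a.e. $\omega$.
\end{defn}

By induction and Subsection \ref{subsec:analytic}, the $k$-good tuples form a coanalytic subset of $\Omega^j$, invariant under permutations of the $j$ entries. A subtuple of a $0$-good tuple is $0$-good. A $k$-good tuple has a $0$-good extension, so it is itself $0$-good.

Any monomial in shifts and conjugates of elements of $\cA$ belongs to $\cA$. By the Stone-Weierstrass theorem, $w$ is therefore $0$-good iff $\Av_Na(n)\psi(\sigma^nw)$ converges for all $a\in\cA$ and $\psi\in C(\Omega^j)$. For the same reason, in this case $(a,a',w)$ is generic for all $a,a'\in\cA$. In particular, the hypothesis of Theorem \ref{thm:general} says that the empty tuple is $0$-good.

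The next lemma trades a doubling of the tuple for one more term. It plays the role of the self-joinings in \cite{Ru98} and of the cube spaces in \cite{ZK14}.

\begin{lem}\label{lem:doubling}
Let $j,k\geq0$ and let $w\in\Omega^j$ be generic for $\rho$. If $(w,w')$ is $k$-good for $\rho$-a.e. $w'$, then $w$ is $(k+1)$-good.
\end{lem}

\begin{proof}
We argue by induction on $k$, for all $j$ at once. Let $k=0$. In $Z=\Omega\times\Omega^j$ consider
$$A=\cA\times\{w\},\qquad B=\cA\times\{w':(w,w')\text{ is $0$-good}\}.$$
The tuple $w$ is $0$-good, so every $(a,w)\in A$ is generic. The first marginal of its measure is carried by the orbit closure of $a$, which lies in $\cA$, and the second marginal is $\rho$. Thus $B$ is conull for this measure. Moreover $(a,w,a',w')$ is generic whenever $a,a'\in\cA$ and $(w,w')$ is $0$-good. Proposition \ref{prop:transfer}, with $X=\Omega^l$, shows that $w$ is $1$-good.

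Now let $k\geq1$ and $\nu\in P_\sigma(\Omega^l)$. By the case $k=0$, $w$ is $1$-good. In particular, for $\nu$-a.e. $\omega$ the tuple $(w,\omega)$ is generic for some $\rho_\omega\in P(\Omega^j\times\Omega^l)$. Define a measure on triples $(\omega,w',\omega')\in\Omega^l\times\Omega^j\times\Omega^l$ by
$$\Theta=\int\delta_\omega\times\rho_\omega\,d\nu(\omega).$$
By dominated convergence,
$$\Theta=\lim_{N\to\infty}\Av_N\int\delta_{(\omega,\,\sigma^nw,\,\sigma^n\omega)}\,d\nu(\omega).$$
Since $\nu$ is invariant, each of the integrals on the right is invariant under $\sigma\times\id\times\sigma$. Hence so is $\Theta$. The $w'$-marginal of $\Theta$ is $\rho$. By uniqueness of disintegration, the conditional law $\Theta_{w'}$ of $(\omega,\omega')$ given $w'$ belongs to $P_\sigma(\Omega^{2l})$ for $\rho$-a.e. $w'$.

For $\rho$-a.e. $w'$ the tuple $(w,w')$ is $k$-good. By definition, $(w,w',\omega,\omega')$ is then $(k-1)$-good for $\Theta_{w'}$-a.e. $(\omega,\omega')$. As this condition is coanalytic, it holds $\Theta$-a.e. Disintegrate $\Theta$ over $\omega$ instead and permute the entries. We find that for $\nu$-a.e. $\omega$,
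$$(w,\omega,w',\omega')\text{ is $(k-1)$-good for $\rho_\omega$-a.e. }(w',\omega').$$
By the inductive hypothesis, $(w,\omega)$ is $k$-good for $\nu$-a.e. $\omega$. Thus $w$ is $(k+1)$-good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The empty tuple is $0$-good and is its own double. By Lemma \ref{lem:doubling} with $j=0$, it is $k$-good for every $k$.

For (II) we may assume $|f_i|\leq1$. Put $\omega_i=(f_i(T_i^nx_i))_{n\in\Z}$. The law of $\omega_i$ under $\mu_i$ is $\sigma$-invariant. Hence, if $(\omega_1,\dots,\omega_{i-1})$ is $(k-i+1)$-good, then $(\omega_1,\dots,\omega_i)$ is $(k-i)$-good for $\mu_i$-a.e. $x_i$. After $k$ steps we reach a $0$-good tuple, which gives (II).

For (I), choose bounded $f_j$ with $\sum_j\|f-f_j\|_1<\infty$. For a.e. $x$, the case $k=1$ of (II) holds for every $f_j$, and $\lim_j\lim_N\Av_N|f-f_j|(T^nx)=0$. As the weights are bounded, (I) follows.
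\end{proof}

\subsection{Admissibility of quasi-unipotent sequences.}
Let $\cQ\subset\Omega$ be the set of quasi-unipotent sequences $F(g^ny)$ with $F$ compactly supported and $|F|\leq1$. There are uncountably many Lie groups and lattices, so the measurability of $\cQ$ needs an argument. We use Uspenskij's method of realizing actions on the Hilbert cube (\cite[Section 9]{K95}).

\begin{lem}\label{lem:admissible}
The set $\cQ$ is admissible.
\end{lem}

\begin{proof}
Clearly $\cQ$ contains $1$ and is closed under conjugation. Product systems show that it is closed under products. The map $y\mapsto(F(g^ny))_{n\in\Z}$ extends to a continuous equivariant map $M^+\to\cQ$ sending $\infty$ to the zero sequence. So $\cQ$ contains orbit closures. It remains to prove analyticity.

Let $I=[0,1]^\N$ and fix $d,r\geq1$. Let $B\subset\R^d$ be the closed Euclidean ball of radius $1/10$ about $0$. Let $\mathcal L$ be the compact set of Lie brackets $c$ on $\R^d$ with $|[v,v']_c|\leq|v||v'|$. The Baker-Campbell-Hausdorff series $v*_cv'$ converges uniformly on $\mathcal L\times B\times B$. Consider the tuples
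$$(c,E,p,\eta,F,v_1,\dots,v_r)\in\mathcal L\times C(\R^d,\Homeo(I))\times I\times P(I)\times C(I,\mathbb D)\times B^r$$
which satisfy:
\begin{enumerate}
\item $E(v)E(v')=E(v*_cv')$ for $v,v'\in B$;
\item $E(v)p\neq p$ for $0<|v|\leq1/r$;
\item $\eta$ is invariant under $E(B)$, and $\eta(E(B)p)\geq1/r$;
\item for every $s\geq1$, $F$ vanishes on $E(B)^sp\setminus E(B)^rp$;
\item all eigenvalues of $e^{\ad v_1}\cdots e^{\ad v_r}$ have modulus one.
\end{enumerate}
The compact sets $E(B)^sp$ depend continuously on $(E,p)$. It follows that (2) is a $G_\delta$ condition and that the others are closed. So these tuples form a Polish space $\mathcal P_{d,r}$, and
$$a(n)=F\big((E(v_1)\cdots E(v_r))^np\big)$$
defines a continuous map $\mathcal P_{d,r}\to\Omega$. We claim that $\cQ$ is the union of the images of these countably many maps.

Take a tuple in $\mathcal P_{d,r}$ and let $G$ be the simply connected Lie group with Lie algebra $(\R^d,c)$. By (1), $\exp v\mapsto E(v)$ is a local homomorphism near the identity. It extends to a continuous action of $G$ on $I$. As $E(v)=E(v/m)^m$ for $v\in B$ and $m\geq1$, the element $\exp v$ acts as $E(v)$ for all $v\in B$. By (2) the stabilizer $\Gamma$ of $p$ is discrete. The orbit map $G/\Gamma\to I$ is continuous and injective. By (3), $\eta$ pulls back to a non-zero finite invariant measure, so $\Gamma$ is a lattice. By (4), $F$ pulls back to a compactly supported continuous function. By (5), $g=\exp v_1\cdots\exp v_r$ is quasi-unipotent. Thus $a\in\cQ$.

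Conversely, let $a(n)=F_0(g^ny)$ be an element of $\cQ$, defined on $M=G/\Gamma$. Multiplying by a circle, we may assume $d=\dim G\geq1$. By Keller's theorem (\cite[Theorem 9.19]{K95}), $P(M^+)$ is homeomorphic to $I$. Identify the two spaces, and identify the Lie algebra of $G$ with $\R^d$, scaled so that its bracket $c$ lies in $\mathcal L$. Let $E(v)$ be the action of $\exp v$ on $P(M^+)$. Put $p=\delta_y$ and $F(\xi)=\int F_0\,d\xi$, and let $\eta$ be the image of the Haar probability measure of $M$ under $y'\mapsto\delta_{y'}$. For all large $r$ we can write $g=\exp v_1\cdots\exp v_r$ with $v_i\in B$, and (1)--(5) hold. The resulting sequence is $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WW}]
By Corollary \ref{cor:cover}(1), every element of $\cQ$ has a mean. By Lemma \ref{lem:admissible} and Theorem \ref{thm:general}, (II) holds for weights in $\cQ$. Let $a(n)=F(g^ny)$ be any quasi-unipotent sequence with $|F|\leq1$, and let $y$ be generic for $\rho\in P(M)$. Choose compactly supported continuous functions $0\leq\chi_j\uparrow1$ on $M$. The sequences $a_j(n)=(F\chi_j)(g^ny)$ belong to $\cQ$ and
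$$\limsup_N\Av_N|a(n)-a_j(n)|\leq\int(1-\chi_j)\,d\rho\xrightarrow[j\to\infty]{}0.$$
Since the $f_i$ are bounded, (II) holds for $a$ with the same null sets. Part (I) follows from the case $k=1$ by the $L^1$ approximation used in the proof of Theorem \ref{thm:general}.
\end{proof}

\begin{rem}\label{rem:entropy}
Suppose a translation $g$ of $M=G/\Gamma$ preserves an ergodic probability measure $\rho$ of positive entropy, as the time-one geodesic map does. Then Theorem \ref{thm:WW}(I) fails for the weights generated by $(M,g)$. Otherwise, taking $X=(M,\rho,g)$ and approximating as in the proof of Theorem \ref{thm:WD}, we would find that this system is weakly disjoint from itself. By \cite{LRR03}, this is impossible for an ergodic system of positive entropy.
\end{rem}

\end{document}
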